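# Bounded convex domains with cocompact automorphism group are symmetric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded convex domain in $\mathbb C^n$ whose full automorphism group acts cocompactly is symmetric. Neither boundary regularity nor a discrete subgroup is assumed. In particular, every bounded convex homogeneous domain is symmetric. We first show that a Kobayashi hyperbolic convex domain with cocompact automorphism group is biholomorphic to a Siegel domain. We then show that a Siegel domain has a bounded convex realization only if it is symmetric. We also determine which tubes over bounded convex bases have bounded convex realizations.

## 1. Introduction

A convex domain in $\mathbb C^n$ is *proper* if it contains no complex line, or equivalently if it is Kobayashi hyperbolic. A domain $D$ is *quasi-homogeneous* if $\operatorname{Aut}(D)K=D$ for some compact $K\subset D$.

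Let $V$ be a real vector space and $\Omega\subset V$ an open convex cone containing no line. Let $W$ be a complex vector space, possibly zero. Let $H:W\times W\to V_{\mathbb C}$ be Hermitian, linear in the first variable, with $H(w,w)\in\overline\Omega\setminus\{0\}$ for $w\ne0$. The associated *Siegel domain* is the proper convex domain
$$\{(z,w)\in V_{\mathbb C}\times W:\ \operatorname{Im}z-H(w,w)\in\Omega\}.$$

### Previous results

Pflug and Zwonek [PZ] studied two problems. The first, Gromov hyperbolicity of convex tubes, was solved by Zimmer [Z3]. The second, recorded by Fornæss and Kim [FoK], asks whether every proper convex domain is biholomorphic to a bounded convex domain. Zimmer [Z2] found counterexamples among tube domains, using an obstruction related to Gromov hyperbolicity. This leaves the problem of deciding which domains have such a realization.

Its classical case concerns homogeneous domains. Every bounded homogeneous domain is biholomorphic to a Siegel domain [VGP], and from dimension four on there are nonsymmetric ones. A conjecture commonly attributed to Gindikin says that only the symmetric ones have bounded convex realizations. The best results we know in this direction are the following.

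* Kai [Ka] proved that a homogeneous Siegel domain is symmetric if its image under a Cayley transform is convex. This treats one explicit family of realizations.
* Frankel [Fr1] proved that a proper convex domain with a *discrete* cocompact group of automorphisms is symmetric. Kuai, Liu and Wu [KLW] recently extended this, for bounded convex domains, to discrete groups of finite covolume.
* Wong [Wo] and Rosay [Ro] proved that a bounded quasi-homogeneous domain with $C^2$ boundary is biholomorphic to the ball.

### New results

**Theorem A.** *Every bounded convex quasi-homogeneous domain in $\mathbb C^n$ is a bounded symmetric domain. In particular, every bounded convex homogeneous domain is symmetric.*

This proves the conjecture above and, for bounded domains, removes discreteness from Frankel's theorem. Nonsymmetric homogeneous Siegel domains show that boundedness is necessary. Theorem A follows at once from the next two theorems.

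**Theorem B.** *Every proper convex quasi-homogeneous domain is biholomorphic to a Siegel domain.*

**Theorem C.** *A Siegel domain, homogeneous or not, is biholomorphic to a bounded convex domain if and only if it is symmetric.*

We also solve the realization problem for the tubes with bounded base studied in [PZ].

**Theorem D.** *Let $B\subset\mathbb R^n$ be a bounded convex domain. Then $\mathbb R^n+iB$ is biholomorphic to a bounded convex domain if and only if $B$ is a parallelotope.*

The proofs of Theorems B, C and D are independent. The homogeneous case of Theorem A needs only Theorem C and [VGP].

Theorem B uses Frankel's rescaling method, but not his uniformization theorem. Lemma 3.6 is a complex analogue of results of Vey [Ve] and Jo [Jo] on affine actions on real convex sets. The principle that boundary faces rigidify convex realizations comes from Mok and Tsai [MT], who treated symmetric domains. The algebraic identities reached in §4.3 are those of Satake's symmetry criterion [Sa, Ch. V]; we verify their sufficiency directly.

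## 2. Preliminaries

Write $\mathbb H$ for the upper half-plane, and $k_D,\kappa_D$ for the Kobayashi distance and metric, normalized by $\kappa_{\mathbb H}(\zeta;1)=1/(2\operatorname{Im}\zeta)$. We use the following standard facts about a proper convex domain $D\subset\mathbb C^n$.

**(F1)** In suitable affine coordinates $D\subset\mathbb H^n$, and closed $k_D$-balls are compact [BS]. The group $\operatorname{Aut}(D)$ is a Lie group acting properly and real-analytically. Its Lie algebra consists of the complete holomorphic vector fields.

**(F2)** Let $r$ be the largest radius such that $p+\zeta v\in D$ for $|\zeta|<r$. Then
$$\frac1{2r}\le\kappa_D(p;v)\le\frac1r .$$
By separation, $1/r=\sup|d\lambda(v)|/\operatorname{Im}\lambda(p)$, taken over complex affine $\lambda:D\to\mathbb H$. Harnack's inequality therefore gives
$$\kappa_D(q;v)\le 2e^{2k_D(p,q)}\kappa_D(p;v).$$

**(F3)** Given $p_j\in D$, there are affine automorphisms $A_j$ of $\mathbb C^n$ such that, along a subsequence, $A_jD$ converges in the local Hausdorff topology to a proper convex domain $D_\infty$, and $A_jp_j\to p_\infty\in D_\infty$ [Fr2]. We call this *rescaling at $p_j$*. Compact subsets of $D_\infty$ eventually lie in $A_jD$, and the Kobayashi distances converge locally uniformly [Z1, §4].

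If $D$ is quasi-homogeneous, then $D_\infty$ is biholomorphic to $D$. Indeed, choose $g_j\in\operatorname{Aut}(D)$ with $g_j^{-1}p_j$ in a fixed compact set. The isometries $A_jg_j$ and their inverses subconverge to mutually inverse holomorphic maps.

**(F4)** If $D-ite$ increases to $\mathbb C^n$ as $t\to\infty$, then $k_D(p+ite,q+ite)\to0$ and $\kappa_D(p+ite;v)\to0$, locally uniformly in $p,q,v\in\mathbb C^n$.

For an open convex cone $\Omega\subset V$ containing no line, put $T_\Omega=V+i\Omega$. Let $\Omega^*$ be the closed dual cone, $G(\Omega)$ the linear automorphism group, and $\mathfrak g(\Omega)$ its Lie algebra. Point stabilizers in $G(\Omega)$ are compact. Real linear maps on $V$ are extended complex-linearly to $V_{\mathbb C}$.

## 3. Proof of Theorem B

For a proper convex domain $D$, put
$$C(D)=\{v\in\mathbb C^n: D+\overline{\mathbb H}v\subset D\}.$$
This is a closed convex cone containing no line. A vector $v$ belongs to it as soon as $\overline D$ contains one half-plane $p+\mathbb Hv$. Let $V$ be its real span and $\Omega$ its relative interior. Then $D+V=D$, $V\cap iV=0$, and $D+T_\Omega\subset D$.

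Among the convex domains biholomorphic to the given quasi-homogeneous domain, call *maximal* those for which $\dim V$ is largest. Fix a maximal $D\subset\mathbb H^n$ and a vector $e\in\Omega$.

### 3.1. Consequences of maximality

**Lemma 3.1.** *Let $U$ be a proper convex domain in a complex vector space, and let $u_0\in U$. Let $\alpha_j$ be affine maps from that space to $\mathbb C^n$, and let $\beta_j:\mathbb C^n\to\mathbb C^N$ be affine. Suppose that:*

* *each compact subset of $U$ is eventually mapped into $D$ by $\alpha_j$;*
* *$\beta_j(D)\subset\mathbb H^N$;*
* *$\beta_j\alpha_j$ converges to an injective affine map.*

*Rescale at $p_j=\alpha_j(u_0)$. Then $A_j\alpha_j$ subconverges to an injective affine map $\alpha$, and $d\alpha(C(U))\subset C(D_\infty)$.*

*Proof.* The maps $A_j\alpha_j$ form a bounded sequence, since otherwise $\overline{D_\infty}$ would contain a complex line. The maps $\beta_jA_j^{-1}$ send a ball of fixed radius about $A_jp_j$ into $\mathbb H^N$, with bounded value at the center. So they too form a bounded sequence. The composites have an injective limit, so any limit $\alpha$ is injective. Finally, $\alpha(U)\subset\overline{D_\infty}$. ∎

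**Lemma 3.2.** *The domains $D-ite$ increase to $\mathbb C^n$.*

*Proof.* Their union is the convex domain $D'=D+V_{\mathbb C}$. Suppose $D'\ne\mathbb C^n$. Take a complex line that meets $D'$ but is not contained in it, and a smooth boundary point $q$ of the planar slice. There is then a vector $v$ such that, for each compact $Q\subset\mathbb H$, we have $q+\varepsilon Qv\subset D'$ for all small $\varepsilon>0$.

Choose an affine $\lambda:D'\to\mathbb H$ with $\lambda(q)=0$. Necessarily $d\lambda(V_{\mathbb C})=0$ and $d\lambda(v)>0$. Normalize so that $d\lambda(v)=1$.

Let $(Q_j)$ be a compact exhaustion of $\mathbb H$. Choose $\varepsilon_j\to0$ and then $s_j\ge1$ such that $q+\varepsilon_jQ_jv+is_je\subset D$. Put $t_j=js_j$ and
$$\alpha_j(z,\zeta)=q+t_jz+\varepsilon_j\zeta v,\qquad \beta_j(p)=\bigl(p/t_j,\ \lambda(p)/\varepsilon_j\bigr).$$
For $z$ in a compact subset of $T_\Omega$, eventually $t_jz-is_je\in T_\Omega$. Also $\beta_j\alpha_j(z,\zeta)\to(z,\zeta)$. So Lemma 3.1 applies with $U=T_\Omega\times\mathbb H$. It gives $\dim C(D_\infty)>\dim V$, contradicting maximality. ∎

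**Lemma 3.3.** *Let $q_j\in D$ satisfy $|q_j|=O(j)$, and put $p_j=q_j+ije$. There is $s>0$ such that, for infinitely many $j$,*
$$\kappa_D(p_j+isje;\xi)\le\tfrac14\kappa_D(p_j;\xi)\qquad\text{for all }\xi\in\mathbb C^n .$$

*Proof.* Pass to a subsequence along which $q_j/j$ converges. Apply Lemma 3.1 with $U=T_\Omega$, $u_0=ie$, $\alpha_j(z)=q_j+jz$ and $\beta_j(p)=p/j$. Then $D_\infty$ is maximal, and $e'=d\alpha(e)$ lies in the relative interior of $C(D_\infty)$.

Since $D_\infty$ is proper, (F2) gives $\kappa_{A_jD}(A_jp_j;\xi)\ge c|\xi|$ for some $c>0$. By Lemma 3.2 applied to $D_\infty$, for large $s$ this domain contains the closed ball of radius $5/c$ about $p_\infty+ise'$. This point is the limit of $A_j(p_j+isje)$. The claim now follows from (F2) and (F3). ∎

### 3.2. A cocompact subgroup preserves $C(D)$

Put $G=\operatorname{Aut}(D)$, with Lie algebra $\mathfrak g$. We regard $V$ as a subalgebra of $\mathfrak g$ consisting of constant fields.

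**Lemma 3.4.** *Let $h\in G$ and $v\in C(D)$. If $X=h_*v$ commutes with $e$, then $X\in C(D)$.*

*Proof.* The flow of $X$ is $\phi_\zeta(q)=h(h^{-1}q+\zeta v)$, defined at least for $\zeta\in\overline{\mathbb H}$. Since $\partial_eX=0$, we have $X(q+ite)=X(q)$ for $t\ge0$, and the flow commutes with these translations.

Fix $p\in D$ and put $f(\zeta)=\phi_\zeta(p)$. As $f(\mathbb H)\subset\mathbb H^n$, we have $|f(ij)|=O(j)$. Put $p_j=f(ij)+ije$. The map $f+ije:\mathbb H\to D$ shows that $\kappa_D(p_j;X(p_j))\le1/(2j)$. By Lemma 3.3, for infinitely many $j$ the point $p_j'=p_j+isje$ satisfies
$$\kappa_D(h^{-1}p'_j;v)=\kappa_D(p'_j;X(p'_j))\le\frac1{8j}.$$
By (F2), $\phi_\zeta(p_j')$ is defined for $|\zeta|<4j$, and hence for $\operatorname{Im}\zeta>-4j$. For $\zeta\in\mathbb H$ it equals $f(\zeta+ij)+i(s+1)je$. Thus $f$ extends to $\{\operatorname{Im}\zeta>-3j\}$, with values in $\mathbb H^n-i(s+1)je$.

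So $f$ is entire, and for infinitely many $j$ the imaginary parts of its coordinates are at least $-Cj$ on $|\zeta|<3j$. By the Borel–Carathéodory inequality, $f$ is affine. Hence $X(p)=f'(0)\in C(D)$ for every $p$. A holomorphic map into the totally real space $V$ is constant. ∎

**Lemma 3.5.** *The closed subgroup $P=\{h\in G:h_*C(D)=C(D)\}$ acts cocompactly on $D$.*

*Proof.* Fix $p\in D$ and choose $g_t\in G$ such that $g_t(p+ite)$ stays in a compact set. For $v\in V$, (F2) and (F4) give $(g_t)_*v\to0$ in $\mathfrak g$. Thus conjugates of $\operatorname{ad}v$ tend to zero, and $\operatorname{ad}v$ is nilpotent.

We use a standard fact [BT, §8]. In a real semisimple Lie algebra, the maximal subalgebras consisting of ad-nilpotent elements are the nilradicals of the minimal parabolic subalgebras. They form a single compact orbit under inner automorphisms.

Choose such a subalgebra of $\mathfrak g/\operatorname{rad}\mathfrak g$ containing the image of $V$, and let $\mathfrak b\subset\mathfrak g$ be its preimage. Then $\mathfrak b$ is solvable and contains $V$, and its normalizer $P_0$ is cocompact in $G$. It suffices to prove $P_0\subset P$.

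Put $\mathcal W=\bigcup_{h\in P_0}h_*C(D)$. We first check that
$$\overline{\mathcal W}\cap-\overline{\mathcal W}=\{0\}.\tag{1}$$
Suppose $Y_j\in\mathcal W$ and $Y_j\to Y$. By (F2), the complex integral curves of the $Y_j$ through a given point are defined on a common half-plane $\operatorname{Im}\zeta>-\varepsilon$. By normality, so is that of $Y$. If also $-Y\in\overline{\mathcal W}$, this curve is entire, hence constant. This proves (1).

The span $\mathfrak m$ of $\mathcal W$ is an ideal of $\mathfrak b$, because $\exp\mathfrak b\subset P_0$. By Lie's theorem, the ad-nilpotent elements of $\mathfrak b$ form a subspace. So $\mathfrak m$ is nilpotent, by Engel's theorem.

If $\mathfrak m$ were not abelian, it would have a noncentral element $Z$ with $[Z,\mathfrak m]$ central. For $Y\in\mathcal W$ and all real $t$,
$$Y+t[Z,Y]=e^{t\operatorname{ad}Z}Y\in\mathcal W .$$
Then (1) gives $[Z,Y]=0$ for all $Y\in\mathcal W$, a contradiction. So $\mathfrak m$ is abelian. Lemma 3.4 now gives $\mathcal W=C(D)$, and hence $P_0\subset P$. ∎

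### 3.3. The slices are cones

Write $\mathbb C^n=V_{\mathbb C}\times W$, and fix a compact $K\subset D$ with $PK=D$. Each $h\in P$ acts on the constant fields $V$ by some $L_h\in G(\Omega)$. Every slice $D\cap(V_{\mathbb C}\times\{w\})$ is convex, and it is nonempty by Lemma 3.2. Hence
$$h(z,w)=(L_hz+a_h(w),\,b_h(w))$$
with $a_h,b_h$ entire. So the action of $P$ extends to $\mathbb C^n$. The extended action is real-analytic, since $h(q)=h(q+ite)-itL_he$.

Fix $p\in D$. The inclusions $p+T_\Omega\subset D\subset\mathbb H^n$ give $\kappa_D(p+ite;v)\asymp|v|/t$ for $v\in V$ and $t\ge1$. If $h\in P$ and $h(p+ite)\in K$, it follows that $|L_hv|\asymp|v|/t$. We can therefore choose $t_j\to\infty$ and $h_j\in P$ with
$$h_j(p+it_je)\to p'\in D,\qquad t_jL_{h_j}\to L\in G(\Omega).\tag{2}$$

**Lemma 3.6.** *There is a map $\Phi:W\to V$ such that $D=\{\operatorname{Im}z-\Phi(w)\in\Omega\}$. The group $P_e=\{h\in P:L_he=e\}$ acts transitively on $S=\{\operatorname{Im}z=\Phi(w)\}$.*

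*Proof.* For $q\in\mathbb C^n$ put $B(q)=\{y\in V:q+iy\in D\}$. This is a nonempty open convex set with recession cone $\overline\Omega$, and $B(hq)=L_hB(q)$ for $h\in P$. Nonempty parallel slices of an open convex set vary continuously in the local Hausdorff topology. Hence
$$S:=\{q:B(q)=\Omega\}$$
is closed and $P$-invariant. By (2),
$$B(p')=\lim t_jL_{h_j}\bigl(B(p)/t_j-e\bigr)=\Omega-Le .$$
So $S$ contains the point $o=p'-iLe$.

We show that $S$ meets every coset of $V_{\mathbb C}$. A nonempty closed convex set containing no line has an extreme point. So the coset contains a point $q$ for which $0$ is an extreme point of $\overline{B(q)}$. Take $y_j\in B(q)$ with $y_j\to0$, and put $q_j=q+iy_j$. By extremality and (F2), $\kappa_D(q_j;v)\to\infty$ uniformly over unit vectors $v\in V$.

Write $q_j=g_jx_j$ with $g_j\in P$ and $x_j\in K$. Since $\kappa_D(q_j;L_{g_j}v)=\kappa_D(x_j;v)\le C|v|$, we get $L_{g_j}\to0$. Given $\varepsilon\in(0,1)$, use (F4) to fix $t$ with $k_D(o+ite,x+ite)<\varepsilon$ for all $x\in K$. Applying $g_j$ gives
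$$k_D(g_jo+itL_{g_j}e,\ q_j+itL_{g_j}e)<\varepsilon .$$
The second point tends to $q$. Since $D\subset\mathbb H^n$, it follows that $\limsup|g_jo-q|\le C\varepsilon$, with $C$ independent of $\varepsilon$. Thus $g_jo\to q$, and $q\in S$. This gives the stated descriptions of $D$ and $S$.

For transitivity, let $P$ act on $D\times T_\Omega$ by $h(q,z)=(hq,L_hz)$. This action is proper and isometric. Consider the invariant subset
$$Z=\{(q+iy,\,iy):q\in S,\ y\in\Omega\}.$$
The first projection is an equivariant homeomorphism $Z\to D$. So $Z/P$, with the Kobayashi distance between orbits, is a compact metric space.

The holomorphic self-map $f(q,z)=(q+z,2z)$ of $D\times T_\Omega$ commutes with $P$ and maps $Z$ onto $Z$. It induces a surjective nonexpanding self-map of $Z/P$. Such a map of a compact metric space is an isometry.

For $q\in S$ we have $f^m(q+ie,ie)=(q+i2^me,\,i2^me)$. By (F4), the forward orbits obtained from any $q,q'\in S$ are asymptotic. Therefore $(q+ie,ie)$ and $(q'+ie,ie)$ define the same point of $Z/P$. This says that $q'\in P_eq$. ∎

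### 3.4. Straightening $\Phi$

We may assume $W\neq0$. The orbit map $P_e\to W$ is a real-analytic submersion, so it has real-analytic local sections. Applying them to a point of $S$ shows that $\Phi$ is real-analytic.

For $\ell\in\Omega^*$, the function $\ell\circ\Phi$ is convex. So the complex Hessian $H_w$ of $\Phi$ at $w$ satisfies $H_w(\xi,\xi)\in\overline\Omega$. Invariance of $S$ gives $\Phi\circ b_h=L_h\Phi+\operatorname{Im}a_h$, and therefore
$$H_{b_h(w)}(b_h'(w)\xi,\,b_h'(w)\xi)=L_hH_w(\xi,\xi).\tag{3}$$
Choose $\ell$ in the interior of $\Omega^*$, fixed by the compact stabilizer of $e$ in $G(\Omega)$. Then $\gamma_w=\ell H_w$ is a $P_e$-invariant semipositive form on $W$. In particular, it has constant rank.

We claim that $\gamma$ is positive definite. Since $\varphi=\ell\circ\Phi$ is convex, $\ker\gamma$ lies in the kernel of its real Hessian. So $d\varphi$ is constant along curves tangent to the bundle $\ker\gamma$. The set $\{d\varphi=d\varphi_0\}$ is the minimum set of a real-analytic convex function, so it is an affine subspace. It therefore contains $\ker\gamma_0$.

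If $\ker\gamma_0\neq0$, then $\varphi$ is real affine on a complex line. So is $\Phi$, because its second directional derivatives there lie in $\overline\Omega\cap\ker\ell=\{0\}$. On that line $\Phi$ is then the imaginary part of a complex affine map, and $S\subset\overline D$ contains a complex line. This contradiction proves the claim. Being homogeneous, the metric $\gamma$ is complete.

Multiply the $h_j$ in (2) on the left by elements of $P_e$, so that $b_j:=b_{h_j}$ fixes $0$. After passing to a subsequence and changing $L$, we still have $t_jL_{h_j}\to L\in G(\Omega)$. By (3), $b_j^*\gamma\le C\gamma/t_j$. So $\sqrt{t_j}\,b_j$ subconverges to an entire map $b:W\to W$. Multiplying (3) by $t_j$ and passing to the limit gives
$$H_0(b'(w)\xi,\,b'(w)\xi)=LH_w(\xi,\xi).$$

Thus $b$ pulls the flat metric $\ell H_0$ back to $\ell LH_w\ge c\gamma_w$, which is complete. So $b$ is a covering map, and hence an automorphism of $W$. Moreover $L\Phi-H_0(b,b)$ is pluriharmonic, so it equals $\operatorname{Im}a$ for an entire map $a:W\to V_{\mathbb C}$. The map
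$$(z,w)\mapsto(Lz-a(w),\,b(w))$$
sends $D$ biholomorphically onto the Siegel domain defined by $\Omega$ and $H_0$. This proves Theorem B. ∎

## 4. Proof of Theorem C

The Harish-Chandra realization of a symmetric domain is bounded and convex, by Hermann's convexity theorem. We prove the converse.

Let $F$ be a biholomorphism from a domain $D$ onto a convex domain. Define
$$m(p,q)=F^{-1}\Bigl(\frac{F(p)+F(q)}2\Bigr),\qquad \Gamma_p(\xi,\eta)=F'(p)^{-1}F''(p)(\xi,\eta).$$
The map $m:D\times D\to D$ is holomorphic, and $m(p,p)=p$. For a smooth curve $c$ with $c(0)=p$,
$$m(c(t),c(-t))=p+\tfrac{t^2}2\bigl(c''(0)+\Gamma_p(c'(0),c'(0))\bigr)+o(t^2).\tag{4}$$

### 4.1. A lemma on cones

We use the following criterion [SV] for a linear map $A$ of $V$:
$$A\in\mathfrak g(\Omega)\iff \ell(Au)=0\ \text{ whenever } u\in\overline\Omega,\ \ell\in\Omega^*,\ \ell(u)=0.\tag{5}$$
Let $\mathfrak p$ be the space of symmetric bilinear maps $a:V\times V\to V$ with $a(v,\cdot)\in\mathfrak g(\Omega)$ for all $v$. Recall that $\Omega$ is *symmetric* if it is homogeneous and self-dual for some inner product.

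**Lemma 4.1.** *Either $\Omega$ is symmetric, or there is $v\ne0$ with $a(v,\cdot)=0$ for all $a\in\mathfrak p$.*

*Proof.* Let $\psi(x)=\log\int_{\Omega^*}\exp(-\ell(x))\,d\ell$. Its Hessian $g$ is an invariant Riemannian metric on $\Omega$, and $-d\psi_x$ lies in the interior of $\Omega^*$. Moreover $d\psi_x(Ax)=-\operatorname{tr}A$ for $A\in\mathfrak g(\Omega)$ [FaK, Ch. I]. Differentiation gives $g_x(Ax,y)=-d\psi_x(Ay)$. For $a\in\mathfrak p$ we obtain
$$g_x(a(x,v),y)=-d\psi_x(a(v,y)),\qquad g_x(a(x,x),y)=\operatorname{tr}a(y,\cdot).\tag{6}$$

Fix $e\in\Omega$. By the first identity, $a(e,\cdot)$ is self-adjoint for $g_e$. By the second, the vector fields $x\mapsto a(x,x)$ are constant in the local coordinates $x\mapsto d\psi_x$. So these fields commute, and $a\mapsto a(e,e)$ is injective. Consequently
$$\mathfrak t=V\oplus\mathfrak g(\Omega)\oplus\mathfrak p$$
is a graded Lie algebra of constant, linear and quadratic vector fields. It contains the Euler field.

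Suppose $\mathfrak t$ has a nonzero abelian ideal. By repeated differentiation, the ideal contains a constant field $v\neq0$. For $a\in\mathfrak p$, it then contains $A=a(v,\cdot)$ and all constant fields in the image of $A$. These commute, so $A^2=0$. Thus $x+tAx\in\Omega$ for all $x\in\Omega$ and $t\in\mathbb R$, which forces $A=0$.

Otherwise $\mathfrak t$ is semisimple, and its Killing form pairs $V$ nondegenerately with $\mathfrak p$. So $a\mapsto a(e,e)$ is bijective. Hence the group $G_1$ generated by the maps $\exp a(e,\cdot)$ has an open orbit through $e$.

The generators are self-adjoint, so $G_1$ preserves both $\Omega$ and its open $g_e$-dual $\Omega'$. Also $e\in\Omega'$, since $g_e(e,\cdot)=-d\psi_e$. Both cones have invariant Riemannian metrics, and an open orbit of an isometry group is closed. Therefore $\Omega=G_1e=\Omega'$. ∎

### 4.2. Constraints from convexity

From now on $D=\{\rho\in\Omega\}\subset E=V_{\mathbb C}\times W$ is a Siegel domain, where $\rho(z,w)=\operatorname{Im}z-H(w,w)$, and $F(D)$ is bounded and convex. Write $\Gamma=(\Gamma^V,\Gamma^W)$. For $w_0\in W$ and $\ell\in\Omega^*$, define complex linear maps on $E$ by
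$$\tau_{w_0}(v,w)=(v+2iH(w,w_0),\,w),\qquad \ell_{w_0}(v,w)=\ell\bigl(v-2iH(w,w_0)\bigr).$$
The differential of $\ell\rho$ at $(z,w_0)$ is $\operatorname{Im}\ell_{w_0}$.

**Lemma 4.2.** *If $y\in\Omega$ and $\rho(p),\rho(q)\in y+\overline\Omega$, then $\rho(m(p,q))\in y+\overline\Omega$.*

*Proof.* Define $f:\mathbb H\to D$ by $f(\zeta)=m(p+(\zeta-i)y,\ q+(\zeta-i)y)$. By (F4), as $t\to\infty$,
$$k_D\bigl(f(it),\,p+i(t-1)y\bigr)\le k_D\bigl(q+i(t-1)y,\,p+i(t-1)y\bigr)\to0 .$$
Let $w_0$ be the $W$-component of $f(i)=m(p,q)$. For $\ell\in\Omega^*\setminus\{0\}$, the affine function $\lambda=\ell_{w_0}+i\ell H(w_0,w_0)$ satisfies
$$\operatorname{Im}\lambda(z,w)=\ell\rho(z,w)+\ell H(w-w_0,w-w_0)>0\quad\text{on }D.$$
It follows that $\operatorname{Im}\lambda(f(it))/t\to\ell(y)$. This quotient is nonincreasing in $t$, by Harnack's inequality. Its value at $t=1$ is $\ell\rho(m(p,q))$. ∎

Fix $\ell\in\Omega^*$, $u\in\overline\Omega\cap\ker\ell$ and $p=(z,w_0)\in D$. For $\xi=(x+isu,w)$ in the real subspace $E_u=(V+i\mathbb Ru)\times W$, consider
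$$c(t)=p+t\,\tau_{w_0}\xi+t^2(iH(w,w),0).$$
Direct calculation gives $\rho(c(t))=\rho(p)+tsu$. For small $t$, Lemma 4.2 with $y=\rho(p)-|ts|u$ gives $\ell\rho(m(c(t),c(-t)))\ge\ell\rho(p)$. By (4),
$$Q(\xi):=2\ell H(w,w)+\operatorname{Im}\ell_{w_0}\Gamma_p(\tau_{w_0}\xi,\tau_{w_0}\xi)\ge0\qquad(\xi\in E_u).\tag{7}$$

**Lemma 4.3.** *Let $\ell,u$ be as above, and let $\nu\in W$ satisfy $\ell H(\nu,\nu)=0$. For $p\in D$ and $\xi\in E$, put $\beta=\Gamma^W_p(\cdot,\xi)|_{V_{\mathbb C}}$. Then, for all $w\in W$,*
$$\text{(a) }\ \ell\Gamma_p^V(u,\xi)=0,\qquad \text{(b) }\ \ell H(\beta(u),w)=0,\qquad \text{(c) }\ \ell H\bigl(\beta(H(\nu,w)),w\bigr)=0 .$$

*Proof.* Let $\eta$ be $(u,0)$ or $(0,\nu)$. Then $\mathbb C\eta\subset E_u$, and $Q(\zeta\eta)=\operatorname{Im}(\zeta^2b)$ for a constant $b$. By (7), $b=0$. Null vectors of a semipositive form lie in its kernel, so $\eta$ and $i\eta$ lie in the kernel of $Q$. For the same reason $\ell H(\nu,\cdot)=0$. Since $E_u$ spans $E$ over $\mathbb C$ and $\tau_{w_0}$ is invertible, we obtain
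$$\ell_{w_0}\Gamma_{(z,w_0)}(\tau_{w_0}\eta,\xi)=0\qquad\text{for all }\xi\in E .$$

Now $\ell_w\Gamma_{(z,w_0)}(\tau_w\eta,\xi)$ is holomorphic in $(z,w_0)$ and antiholomorphic in $w$. It vanishes for $w=w_0$, so it vanishes identically. For $\eta=(u,0)$, its terms of degree $0$ and $1$ in $\bar w$ give (a) and (b). For $\eta=(0,\nu)$, its term of degree $2$ gives (c). ∎

Boundedness of $F$ enters only in the next lemma.

**Lemma 4.4.** *The cone $\Omega$ is symmetric. For each $e\in\Omega$, the vectors $\Gamma_p^W(e,\xi)$, with $p\in D$ and $\xi\in E$, span $W$.*

*Proof.* By (a) and (5), the real and imaginary parts of $\Gamma_p^V|_{V\times V}$ belong to $\mathfrak p$. Suppose $\Omega$ is not symmetric. Lemma 4.1 gives $v\in V\setminus\{0\}$ with $\Gamma_p^V(v,v)=0$ for all $p$. Inequality (7) for $\xi=(v,0)$ then reads
$$\operatorname{Re}\ell H\bigl(\Gamma^W_{(z,w_0)}(v,v),\,w_0\bigr)\le0 .$$
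Take $z\in T_\Omega$, $\ell$ in the interior of $\Omega^*$, and $w_0=\varepsilon\,\Gamma^W_{(z,0)}(v,v)$. Dividing by $\varepsilon$ and letting $\varepsilon\downarrow0$ gives $\Gamma^W_{(z,0)}(v,v)=0$. So $s\mapsto F(z+sv,0)$ is affine and nonconstant on $\mathbb R$. This contradicts boundedness.

If the second assertion fails, there is a nonzero complex linear functional $\mu$ on $E$ with $\mu\Gamma_p(e,\cdot)=0$ for all $p$. Put $J(t)=F'(ite,0)$. Then
$$(J^{-1})'=-i\,\Gamma_{(ite,0)}(e,\cdot)\,J^{-1},$$
so $\mu J(t)^{-1}$ is a constant $\mu_0$. The domain $D$ contains balls about $(ite,0)$ with radii tending to infinity. Hence $J(t)\to0$ by Cauchy's estimates, and $\mu=\mu_0J(t)\to0$. This is a contradiction. ∎

### 4.3. Construction of the symmetry

Since $\Omega$ is symmetric, $V$ is a Euclidean Jordan algebra whose cone of squares is $\overline\Omega$. Denote its product by $\circ$ and its unit by $e$. The cone is self-dual for the associative trace form $\langle\cdot,\cdot\rangle$, which we extend bilinearly. We use these standard facts [FaK, Chs. III and X]:

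* every element of $V$ is a real combination of orthogonal idempotents with sum $e$;
* orthogonal elements of $\overline\Omega$ have product zero;
* elements of $T_\Omega$ are invertible.

Define an inner product on $W$ and operators $R_x$, for $x\in V_{\mathbb C}$, by
$$(w|w')=\langle e,H(w,w')\rangle,\qquad (R_xw|w')=\langle x,H(w,w')\rangle .$$
Then $R_e=I$, $R_x^*=R_{\bar x}$, and $R_x\ge0$ for $x\in\overline\Omega$.

Let $c$ be an idempotent, and let $\beta$ be as in Lemma 4.3. By (b), $R_{e-c}\beta(c)=0$ and $R_c\beta(e-c)=0$. So $\beta(c)=R_c\beta(e)$. By linearity, $\beta(x)=R_x\beta(e)$ for all $x\in V_{\mathbb C}$.

The vectors $\beta(e)$ span $W$ by Lemma 4.4, so $R_{e-c}R_c=0$. Thus each $R_c$ is an orthogonal projection. Orthogonal projections with sum $I$ are mutually orthogonal, so $R_{x^2}=R_x^2$ for $x\in V$. Polarizing gives, for $x,y\in V$,
$$R_xR_y+R_yR_x=2R_{x\circ y},\qquad\text{and hence}\qquad \operatorname{Re}H(R_xw,w)=x\circ H(w,w).\tag{8}$$

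Next apply (c) with $\ell=\langle c,\cdot\rangle$ and $\nu=R_{e-c}w$. It gives $(R_cR_{H(\nu,w)}\beta(e)\,|\,w)=0$ for all $\beta$. Taking adjoints,
$$R_{H(w,R_{e-c}w)}R_cw=0 .$$
Put $h=H(w,w)$. This identity, used for $c$ and then for $e-c$, gives
$$R_hR_cw=R_{H(w,R_cw)}R_cw=R_{H(w,R_cw)}w.$$
By linearity, $R_hR_xw=R_{H(w,R_xw)}w$ for all $x\in V$. Therefore
$$(R_hR_xw|w)=\langle H(w,R_xw),h\rangle=(R_xR_hw|w).$$
The outer terms are complex conjugates of each other, so they are real. As $x$ is arbitrary,
$$\operatorname{Im}H(R_hw,w)=0.\tag{9}$$

*The domain $D$ is homogeneous.* The affine automorphisms
$$(z,w)\mapsto\bigl(z+x+2iH(w,w_0)+iH(w_0,w_0),\ w+w_0\bigr),\qquad x\in V,\ w_0\in W,$$
act transitively on each level set of $\rho$. For $x\in V$, (8) shows that $\dot\rho=2x\circ\rho$ along the linear field $(2x\circ z,R_xw)$. The map $u\mapsto x\circ u$ lies in $\mathfrak g(\Omega)$ by (5), so these flows preserve $D$. At time one they carry the level $e$ to the level $\exp(2x)$, which is an arbitrary point of $\Omega$.

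*The domain $D$ has a symmetry.* Consider the field $X(z,w)=(e+z^2,\,R_zw)$. Its integral curves starting in $D$ exist in $E$ for all real times. Indeed,
$$z(t)=(e\sin t+z_0\cos t)\circ(e\cos t-z_0\sin t)^{-1},$$
and the equation for $w$ is linear. Write $z=x+i(\rho+h)$. By (8) and (9), along these curves
$$\dot\rho=M\rho,\qquad\text{where}\quad Mu=2x\circ u+2\operatorname{Im}H(R_uw,w).$$

Let $u,u'\in\overline\Omega$ be orthogonal. Then $u\circ u'=0$, so $\operatorname{tr}(R_{u'}R_u)=0$ by (8). Positivity gives $R_{u'}R_u=0$. Hence $\langle u',Mu\rangle=0$, and $M\in\mathfrak g(\Omega)$ by (5). So $\rho(t)$ remains in $\Omega$, and $X$ is complete on $D$.

The field $X$ vanishes at $(ie,0)$, with linearization $(v,w)\mapsto(2iv,iw)$. Compose its time-$\pi/2$ map with the automorphism $(z,w)\mapsto(z,iw)$. The result fixes $(ie,0)$ and has derivative $-I$ there. By Cartan's uniqueness theorem it is an involution. Since $D$ is homogeneous, it is symmetric. This proves Theorem C, and with it Theorem A. ∎

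## 5. Proof of Theorem D

The tube over a parallelotope is biholomorphic to a polydisc. Conversely, let $F$ map $T=\mathbb R^n+iB$ biholomorphically onto a bounded convex domain, and define $m$ and $\Gamma$ as in §4. Fix $p_0\in T$. For $x\in\mathbb R^n$ put
$$u(x)=\log|\det F'(p_0+x)|,\qquad \delta(x)=\operatorname{dist}\bigl(F(p_0+x),\partial F(T)\bigr).$$

**Decay of the Jacobian.** Projection onto strips of bounded width gives $k_T(p_0,p_0+x)\ge c|x|$. The distance to the boundary is concave on $F(T)$. Integrating (F2) along a segment of $F(T)$ therefore gives $k_T(p_0,p_0+x)\le C+C\log^+(1/\delta(x))$. So $\delta$ decays exponentially.

The tube contains a ball of fixed radius about each $p_0+x$. Hence $F'(p_0+x)$ is bounded. By the Schwarz lemma, its component normal to a nearest supporting hyperplane is $O(\delta(x))$. Thus, with new constants,
$$u(x)\le C-c|x|.\tag{10}$$

**Averaging.** The maps $m_x(p,q)=m(p+x,q+x)-x$ have bounded imaginary parts and satisfy $m_x(p_0,p_0)=p_0$. So they are locally uniformly bounded. By (4), $\Gamma_{p_0+x}$ is bounded in $x$. Since $\partial_vu=\operatorname{Re}\operatorname{tr}\Gamma_{p_0+x}(v,\cdot)$, the function $u$ is Lipschitz.

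Fix $v\in\mathbb R^n\setminus\{0\}$. Let $\mu_R$ be the distribution of $sv+x'$, where $(s,x')$ is uniform on $[0,R^2]\times[0,R]^n$. These measures are asymptotically translation invariant. By (10) and the Lipschitz bound,
$$\limsup_{R\to\infty}\int\partial_vu\,d\mu_R\le-c|v|.$$

Let $\bar m:T\times T\to\overline T$ be a subsequential limit of $\int m_x\,d\mu_R$. It commutes with simultaneous real translations. Being holomorphic, it has the form
$$\bar m(p,q)=\frac{p+q}2+f\Bigl(\frac{p-q}2\Bigr),$$
with $f$ holomorphic near $\mathbb R^n$. By (4), $a=f''(0)$ is the corresponding limit of the averages of $\Gamma_{p_0+x}$. In particular,
$$\operatorname{tr}a(v,\cdot)\ne0.\tag{11}$$

For real $x$ we have $\bar m(p+x,p-x)=p+f(x)$, so $\overline B+\operatorname{Im}f(x)\subset\overline B$. As $B$ is bounded, $f$ is real on $\mathbb R^n$.

**The boundary condition.** Call a functional $\ell$ a *regular normal* if it is the inner normal at a point $y\in\partial B$ with a unique supporting hyperplane. If $\ell(h_1),\ell(h_2)>0$, then $y+\varepsilon h_1$ and $y+\varepsilon h_2$ lie in $B$ for small $\varepsilon>0$. Evaluating $\bar m$ at $x+i(y+\varepsilon h_1)$ and $-x+i(y+\varepsilon h_2)$ gives, to first order in $\varepsilon$,
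$$\ell(h_1+h_2)+\ell f'(x)(h_1-h_2)\ge0 .$$
Let $h_2\to0$ and let $h_1$ tend to any vector of $\ker\ell$. We find that $\ell f'(x)$ vanishes on $\ker\ell$. Differentiating in $x$ shows that
$$\ell\circ a\in\mathbb R\,\ell\otimes\ell\qquad\text{for every regular normal }\ell.\tag{12}$$

**Conclusion.** A convex body is the intersection of its supporting half-spaces at regular points. So we can choose a basis $\ell_1,\dots,\ell_n$ of regular normals, with dual basis $v_1,\dots,v_n$. A tensor satisfying (12) has the form $\sum_j c_j\,\ell_j\otimes\ell_j\,v_j$, where $c_j=\operatorname{tr}a(v_j,\cdot)$.

Apply the construction with $v=v_1,\dots,v_n$. By (11), a generic linear combination of the resulting tensors satisfies (12) and has every $c_j\neq0$.

If $\ell=\sum b_j\ell_j$ is any regular normal, (12) says that $\sum b_jc_j\,\ell_j\otimes\ell_j$ has rank at most one. So $\ell$ is a multiple of a single $\ell_j$. Hence $B$ is a parallelotope. ∎
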